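\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\def\dom{{\rm dom\,}}
\def\tr{{\rm trace}}
\def\la{\langle}
\def\ra{\rangle}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\lmax{\lambda_{\max}}

\title{\textbf{Adaptive Accelerated Gradient Methods in the Maximum and Spectral Norms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first-order methods for composite convex problems in which smoothness and distances are measured in the maximum norm or in the spectral norm. If only the gradient is Lipschitz continuous, it is known that in high dimension the error after $N$ oracle calls cannot be essentially smaller than $N^{-1}$. We show that a Lipschitz continuous Hessian restores the accelerated rate, although the Hessian is never evaluated. For the maximum norm we obtain $\mathcal{O}(N^{-2})$, with no dependence on the dimension, and $\mathcal{O}(N^{-1-\nu})$ when the Hessian is $\nu$-H\"older continuous. For the spectral norm the same rates hold up to a squared logarithm. Lower bounds show that these estimates are tight in all parameters, up to logarithmic factors. The methods use no smoothness constants. Their regularization parameter is a matrix, which is enlarged whenever an inner solver fails a progress test. The same technique minimizes the largest eigenvalue of an affine matrix function over a box or a spectral ball in $\tilde{\mathcal{O}}(\epsilon^{-1})$ iterations, with a bound governed by the induced norm of the linear part.
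\end{abstract}

\section{Introduction}

\subsection{Motivation}

In a Euclidean space, $N$ gradient evaluations suffice to minimize a smooth convex function with error $\mathcal{O}(N^{-2})$ \cite{NES04}. Many problems come with a different geometry, such as the maximum norm for box constraints and network flows, or the spectral norm for matrix variables. In these two norms acceleration is lost. Guzm\'an and Nemirovski \cite{GUN} proved that in high dimension the worst-case error is at least of order $1/(N\ln N)$, so the conditional gradient method is nearly optimal.

The known ways around this barrier need special structure or a stronger oracle. Area convexity \cite{SHE,JT} applies to bilinear games with explicitly given coefficients. Accelerated variants of AdaGrad \cite{ENV,KOV,XIE} assume that one structured matrix, for example a diagonal one, dominates all the Hessians. Their bounds contain its trace, which can exceed the Lipschitz constant by a factor of the order of the dimension (Remark \ref{rem:3.1}). Finally, if the Hessian is Lipschitz continuous, \emph{second-order} methods converge as $N^{-2}$ in any norm \cite{DN}, and for the maximum norm this is nearly optimal \cite{CGM}. For \emph{first-order} methods on the same class, these results leave a gap between $N^{-1}$ and $N^{-2}$, which to our knowledge has remained open. Higher-order smoothness does help gradient methods on nonconvex problems \cite{CDHS,XJC}. On Euclidean convex problems it does not, because the worst functions are quadratic.

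Here we close this gap. Let $L$ be the Lipschitz constant of the gradient, $H_\nu$ the H\"older constant of the Hessian, and $R$ the diameter of the feasible set, all in the given norm. We prove that, up to logarithmic factors, the minimax error of deterministic first-order methods in high dimension is
\begin{equation}
\frac{LR^{2}}{N^{2}}+\min\left\{\frac{LR^{2}}{N},\ \frac{H_{\nu}R^{2+\nu}}{N^{1+\nu}}\right\}.
\label{eq:1.1}
\end{equation}
For the maximum norm, the upper bound holds with an absolute constant. We also minimize $\lmax(\A x+C)$ in $\tilde{\mathcal{O}}(\|\A\|R/\epsilon)$ iterations, where $\|\A\|$ is the induced norm of the linear map $\A$. In terms of this norm, the best nearly dimension-free bound that we know of is $\tilde{\mathcal{O}}(\|\A\|^{2}R^{2}/\epsilon^{2})$. The $\tilde{\mathcal{O}}(\epsilon^{-1})$ bound of \cite{JT} for boxes in $\R^n$ involves a constant that can be $\sqrt{n}$ times larger than $\|\A\|$.

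Our progress test is modeled on the adaptive technique of Grapiglia and Nesterov \cite{GN}. In their work, higher-order smoothness makes an auxiliary function smooth relative to a scaling function, provided that a regularization parameter exceeds an unknown threshold. A gradient-type inner solver is run with a trial parameter and is interrupted when it violates the estimate that would hold above the threshold. The violation certifies that the parameter must grow. We use a similar test on single steps, with a \emph{matrix} as the parameter, so that the certificate also tells us in which directions to regularize. The accelerated rate rests on a new observation. The iterates of an accelerated method move slowly, so the Hessians along the trajectory have small total variation. By Grothendieck's inequality, one matrix of small trace then dominates all of them, even if no such matrix exists for the whole feasible set.

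Several ingredients of the methods are not ours. The inner iteration is the accelerated scheme of \cite{AT}. The update in Section 3 is the AdaGrad rule \cite{DHS} applied to gradient differences, as in \cite{KLBC,JRGS}. The update in Section 4 is a matrix version of the multiplicative rules of \cite{BL,ENV}, and left and right preconditioners go back to \cite{GKS}. Section 6 uses the corrected exponential weights of \cite{SL}.

\subsection{Contents}

Section 2 states the problem, introduces the inner solver and bounds the curvature along its trajectory. Sections 3 and 4 treat the maximum norm and the spectral norm, respectively. The lower bounds are proved in Section 5. Section 6 deals with eigenvalue minimization.

\subsection{Notations}

We write $\la\cdot,\cdot\ra$ for the standard inner product of vectors or matrices. The normed space $(\E,\|\cdot\|)$ and the \emph{square} $S(h)$ of $h\in\E$ are given by one of two settings.
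\begin{itemize}
\item[(I)] $\E=\R^{n}$, $\|h\|=\max_{i}|h^{(i)}|$, and $S(h)$ is the diagonal matrix with entries $(h^{(i)})^{2}$.
\item[(II)] $\E=\R^{n_{1}\times n_{2}}$, $n=n_{1}+n_{2}$, $\|h\|$ is the largest singular value, and $S(h)$ is the block-diagonal matrix with blocks $hh^{T}$ and $h^{T}h$.
\end{itemize}
In both cases $S(h)$ is an $n\times n$ matrix and $0\preceq S(h)\preceq\|h\|^{2}I$. A \emph{regularization parameter} is a positive definite $n\times n$ matrix $M$ with the same diagonal or block-diagonal pattern. It defines a Euclidean norm by $\|h\|_{M}^{2}=\tr(MS(h))$. For a self-adjoint operator $B$ on $\E$ we put
\[
\|B\|=\max\left\{|\la Bu,w\ra|:\ \|u\|\le1,\ \|w\|\le1\right\},
\]
and norms of trilinear forms are defined in the same way. The symbol $\tilde{\mathcal{O}}$ hides logarithms, including those of the dimensions.

\section{Problem Statement and Auxiliary Results}

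Our problem is
\begin{equation}
\min_{x\in\E}\ \tilde f(x)\equiv f(x)+\psi(x).
\label{eq:2.1}
\end{equation}
Here $f:\E\to\R$ is convex and twice continuously differentiable. The function $\psi$ is known, proper, closed and convex, and $\|x-y\|\le R$ for all $x,y\in\dom\psi$, with $R>0$ given. We denote a solution by $x^{*}$. For some $\nu\in[0,1]$ and all $x,y\in\dom\psi$, we assume that
\begin{equation}
\|\nabla^{2}f(x)\|\le L,\qquad \|\nabla^{2}f(x)-\nabla^{2}f(y)\|\le H_{\nu}\|x-y\|^{\nu}.
\label{eq:2.2}
\end{equation}
The first inequality implies the second one with $\nu=0$ and $H_{0}=2L$. The methods access $f$ only through $\nabla f$, and they do not use $L$, $\nu$ or $H_{\nu}$.

We rely on two classical theorems; see \cite{PIS} for an account of both.
\begin{itemize}
\item \emph{Grothendieck's inequality.} In setting (I), for all vectors $z_{1},\ldots,z_{n}$ of a real Euclidean space,
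$|\sum_{i,l}B_{il}\la z_{i},z_{l}\ra|\le K_{G}\|B\|\max_{i}\la z_{i},z_{i}\ra$, where $K_{G}<2$.
\item \emph{The Pisier--Haagerup inequality} \cite{HAA}. Let $\beta$ be a complex bilinear form on $\mathbb{C}^{n\times n}$, with norm $\|\beta\|$ relative to the spectral norm. There are states (positive linear functionals equal to one at $I$) $\omega_{1},\ldots,\omega_{4}$ such that, for all $a$ and $b$,
\[
|\beta(a,b)|\le\|\beta\|\left[\omega_{1}(a^{*}a)+\omega_{2}(aa^{*})\right]^{\frac12}\left[\omega_{3}(b^{*}b)+\omega_{4}(bb^{*})\right]^{\frac12}.
\]
\end{itemize}
From now on, $K=2$ in setting (I) and $K=8$ in setting (II).

\begin{lemma}
\label{lem:2.1}
For every self-adjoint operator $B$ on $\E$ and all $u_{1},\ldots,u_{N}\in\E$,
\[
\sum_{k}\la Bu_{k},u_{k}\ra\le K\|B\|\,\lmax\Big(\sum_{k}S(u_{k})\Big).
\]
\end{lemma}

\begin{proof}
In setting (I), apply Grothendieck's inequality with $z_{i}=(u_{1}^{(i)},\ldots,u_{N}^{(i)})$.

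In setting (II), extend $\la B\,\cdot,\cdot\ra$ bilinearly to complex matrices. Let $\beta(a,b)$ be its value on the upper right $n_{1}\times n_{2}$ blocks of $a,b\in\mathbb{C}^{n\times n}$. The real and imaginary parts of such a block have norm at most that of the whole matrix, so $\|\beta\|\le4\|B\|$. Let $\hat u_{k}$ have $u_{k}$ in this block and zeros elsewhere. Then $\hat u_{k}^{*}\hat u_{k}\preceq S(u_{k})$ and $\hat u_{k}\hat u_{k}^{*}\preceq S(u_{k})$. The Pisier--Haagerup inequality and the inequality of the means give
\[
\la Bu_{k},u_{k}\ra=\beta(\hat u_{k},\hat u_{k})\le2\|B\|\sum_{j=1}^{4}\omega_{j}(S(u_{k})).
\]
It remains to sum over $k$ and to use $\omega_{j}(X)\le\lmax(X)$ for $X\succeq0$.
\end{proof}

The same estimate holds for a varying operator if its norm is replaced by its total variation.

\begin{lemma}
\label{lem:2.2}
Let $B_{0}=0$ and let $B_{1},\ldots,B_{N}$ be self-adjoint. For all $u_{1},\ldots,u_{N}\in\E$,
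\[
\sum_{k=1}^{N}\la B_{k}u_{k},u_{k}\ra\le K\Big(\sum_{k=1}^{N}\|B_{k}-B_{k-1}\|\Big)\lmax\Big(\sum_{k=1}^{N}S(u_{k})\Big).
\]
\end{lemma}

\begin{proof}
The left-hand side equals $\sum_{j=1}^{N}\sum_{k=j}^{N}\la(B_{j}-B_{j-1})u_{k},u_{k}\ra$. Apply Lemma \ref{lem:2.1} to each inner sum and use $\sum_{k\ge j}S(u_{k})\preceq\sum_{k\ge1}S(u_{k})$.
\end{proof}

We also need the usual estimate for proximal steps with a growing parameter.

\begin{lemma}
\label{lem:2.3}
Let $M_{1}\preceq\cdots\preceq M_{N+1}$ be regularization parameters, $v_{0}\in\dom\psi$, $a_{k}>0$, $g_{k}\in\E$, and
\begin{equation}
v_{k}=\arg\min_{v\in\E}\left\{a_{k}\left[\la g_{k},v\ra+\psi(v)\right]+\tfrac12\|v-v_{k-1}\|_{M_{k}}^{2}\right\},\qquad h_{k}=v_{k}-v_{k-1}.
\label{eq:2.3}
\end{equation}
Then, for every $x\in\dom\psi$,
\[
\sum_{k=1}^{N}a_{k}\left[\la g_{k},v_{k}-x\ra+\psi(v_{k})-\psi(x)\right]\le\frac{R^{2}}{2}\tr(M_{N+1})-\frac12\sum_{k=1}^{N}\|h_{k}\|_{M_{k}}^{2}.
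\]
\end{lemma}

\begin{proof}
The objective in (\ref{eq:2.3}) is $1$-strongly convex in the norm $\|\cdot\|_{M_{k}}$. Hence the $k$th term on the left is at most
\[
\tfrac12\|x-v_{k-1}\|_{M_{k}}^{2}-\tfrac12\|x-v_{k}\|_{M_{k}}^{2}-\tfrac12\|h_{k}\|_{M_{k}}^{2}.
\]
Put $M_{0}=0$. Since $M_{k}-M_{k-1}\succeq0$ and $S(x-v_{k-1})\preceq R^{2}I$,
\begin{align*}
\sum_{k=1}^{N}\left(\|x-v_{k-1}\|_{M_{k}}^{2}-\|x-v_{k}\|_{M_{k}}^{2}\right)&\le\sum_{k=1}^{N}\tr\big((M_{k}-M_{k-1})S(x-v_{k-1})\big)\\
&\le R^{2}\tr(M_{N+1}).\qedhere
\end{align*}
\end{proof}

The inner solver is an accelerated gradient method with a fixed parameter and with the coefficients
\[
a_{k}=k(k+1),\qquad A_{k}=\sum_{j=1}^{k}a_{j}=\frac{k(k+1)(k+2)}{3},\qquad\gamma_{k}=\frac{a_{k}}{A_{k}}=\frac{3}{k+2}.
\]

\begin{mdframed}
\noindent\textbf{Algorithm 1}\\[0.2cm]
\textbf{Step 0.} The input consists of a counter $k\ge0$, points $x_{k},v_{k}\in\dom\psi$ and a regularization parameter $M$.\\[0.2cm]
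\textbf{Step 1.} Set $k:=k+1$, $M_{k}=M$, and
\[
y_{k}=(1-\gamma_{k})x_{k-1}+\gamma_{k}v_{k-1}.
\]
Compute $v_{k}$ and $h_{k}$ by (\ref{eq:2.3}) with $g_{k}=\nabla f(y_{k})$. Set
\[
x_{k}=(1-\gamma_{k})x_{k-1}+\gamma_{k}v_{k},\qquad e_{k}=a_{k}\left[\nabla f(x_{k})-\nabla f(y_{k})\right].
\]
\textbf{Step 2.} If
\begin{equation}
\la e_{k},h_{k}\ra\le\tfrac12\|h_{k}\|_{M}^{2},
\label{eq:2.4}
\end{equation}
go to Step 1. Otherwise, stop and return $(k,x_{k},v_{k},h_{k},e_{k})$.
\end{mdframed}

Since $x_{k}-y_{k}=\gamma_{k}h_{k}$, we have
\begin{equation}
e_{k}=B_{k}h_{k},\qquad B_{k}=a_{k}\gamma_{k}J_{k},\qquad J_{k}=\int_{0}^{1}\nabla^{2}f(y_{k}+\tau(x_{k}-y_{k}))\,{\rm d}\tau\succeq0.
\label{eq:2.5}
\end{equation}
Thus (\ref{eq:2.4}) holds whenever $\|\cdot\|_{M}^{2}$ dominates the quadratic form of $2B_{k}$. A failure certifies that $M$ is too small in the direction $h_{k}$. Our methods then enlarge $M$ and resume Algorithm 1 from the returned state. The counter is never reset, so $x_{N}$ is the point obtained after $N$ inner iterations in total, that is, after $2N$ gradient evaluations. For fixed $N$, we denote by $\F$ the set of indices $k\le N$ at which the test fails. The next theorem shows that only these iterations can slow the solver down.

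\begin{theorem}
\label{thm:2.1}
Suppose that Algorithm 1 is started with $k=0$ and is resumed after each stop, with $M_{1}\preceq M_{2}\preceq\cdots$. Then, for all $N\ge1$,
\begin{equation}
A_{N}\big(\tilde f(x_{N})-\tilde f(x^{*})\big)\le\frac{R^{2}}{2}\tr(M_{N+1})+\sum_{k\in\F}\left(\la e_{k},h_{k}\ra-\tfrac12\|h_{k}\|_{M_{k}}^{2}\right).
\label{eq:2.6}
\end{equation}
\end{theorem}

\begin{proof}
Let $\ell_{k}(x)=f(y_{k})+\la g_{k},x-y_{k}\ra+\psi(x)$. This function is convex and $\ell_{k}\le\tilde f$. By convexity, $f(x_{k})\le f(y_{k})+\la\nabla f(x_{k}),x_{k}-y_{k}\ra$. Since $A_{k}(x_{k}-y_{k})=a_{k}h_{k}$, we get
\begin{align*}
A_{k}\tilde f(x_{k})&\le A_{k}\ell_{k}(x_{k})+\la e_{k},h_{k}\ra\\
&\le A_{k-1}\tilde f(x_{k-1})+a_{k}\ell_{k}(v_{k})+\la e_{k},h_{k}\ra\\
&\le A_{k-1}\tilde f(x_{k-1})+a_{k}\tilde f(x^{*})+a_{k}\left[\ell_{k}(v_{k})-\ell_{k}(x^{*})\right]+\la e_{k},h_{k}\ra.
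\end{align*}
Sum over $k$ and apply Lemma \ref{lem:2.3} with $x=x^{*}$. This gives (\ref{eq:2.6}) with the sum taken over all $k\le N$. The terms with $k\notin\F$ are nonpositive by (\ref{eq:2.4}).
\end{proof}

The continuity of the Hessian enters our upper bounds only through the following lemma. Define
\[
V_{N}=3LN+18H_{\nu}R^{\nu}N^{2-\nu},\qquad\Delta_{N}=\frac{LR^{2}}{N^{2}}+\frac{6H_{\nu}R^{2+\nu}}{N^{1+\nu}}.
\]
Since $A_{N}\ge N^{3}/3$, we have
\begin{equation}
\frac{R^{2}V_{N}}{A_{N}}\le9\Delta_{N}.
\label{eq:2.7}
\end{equation}

\begin{lemma}
\label{lem:2.4}
Let (\ref{eq:2.2}) hold. For any choice of the parameters $M_{k}$ and all $u_{k}\in\E$, the operators in (\ref{eq:2.5}) satisfy
\[
\sum_{k\in\F}\la B_{k}u_{k},u_{k}\ra\le KV_{N}\,\lmax\Big(\sum_{k\in\F}S(u_{k})\Big).
\]
\end{lemma}

\begin{proof}
Let $2\le k\le N$. Every point of the segment $[y_{k},x_{k}]$ has the form $x_{k-1}+\gamma_{k}(v-x_{k-1})$ with $v\in\dom\psi$. So it lies within distance $\gamma_{k}R$ of $x_{k-1}$. The segment $[y_{k-1},x_{k-1}]$ has length at most $\gamma_{k-1}R$. Hence any point of the first segment is within $6R/k$ of any point of the second, and
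\[
\|J_{k}-J_{k-1}\|\le H_{\nu}(6R/k)^{\nu}\le6H_{\nu}R^{\nu}k^{-\nu}.
\]
The numbers $w_{k}=a_{k}\gamma_{k}=3k(k+1)/(k+2)$ are increasing, and $w_{k}\le3k$. Therefore
\begin{align*}
\|B_{k}-B_{k-1}\|&\le(w_{k}-w_{k-1})\|J_{k}\|+w_{k-1}\|J_{k}-J_{k-1}\|\\
&\le(w_{k}-w_{k-1})L+18H_{\nu}R^{\nu}N^{1-\nu}.
\end{align*}
Together with $\|B_{1}\|\le w_{1}L$, this gives $\sum_{k=1}^{N}\|B_{k}-B_{k-1}\|\le V_{N}$. Now apply Lemma \ref{lem:2.2} with $u_{k}=0$ for $k\notin\F$.
\end{proof}

\section{Adaptive Method for the Maximum Norm}

In this section we work in setting (I). After a failure, each diagonal entry of the parameter is increased according to the corresponding coordinate of $e_{k}$.

\begin{mdframed}
\noindent\textbf{Algorithm 2}\\[0.2cm]
\textbf{Step 0.} Take $x_{0}\in\dom\psi$ and $\mu>0$. Set $v_{0}=x_{0}$, $M_{1}=(\mu/n)I$ and $k:=0$.\\[0.2cm]
\textbf{Step 1.} Run Algorithm 1 from $(k,x_{k},v_{k})$ with parameter $M_{k+1}$, until it returns a new state $(k,x_{k},v_{k},h_{k},e_{k})$.\\[0.2cm]
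\textbf{Step 2.} Set
\begin{equation}
M_{k+1}=\left(M_{k}^{2}+R^{-2}S(e_{k})\right)^{\frac12}
\label{eq:3.1}
\end{equation}
and go to Step 1.
\end{mdframed}

If $\psi$ is the indicator function of a box, an inner iteration costs two gradients and $\mathcal{O}(n)$ arithmetic operations. We first bound the growth of the parameter in terms of
\[
W=\sum_{k\in\F}\la e_{k},h_{k}\ra\ge0.
\]

\begin{lemma}
\label{lem:3.1}
Let (\ref{eq:2.2}) hold. The parameters of Algorithm 2 satisfy
\[
R\left(\tr(M_{N+1})-\mu\right)\le\sqrt{2V_{N}W}.
\]
\end{lemma}

\begin{proof}
Put $s_{i}=\big(\sum_{k\in\F}(e_{k}^{(i)})^{2}\big)^{1/2}$. By (\ref{eq:3.1}), the $i$th diagonal entry of $M_{N+1}$ is at most $\mu/n+s_{i}/R$. So it suffices to bound $\sum_{i}s_{i}$.

For $k\in\F$ define $u_{k}^{(i)}=e_{k}^{(i)}/s_{i}$ if $s_{i}>0$, and $u_{k}^{(i)}=0$ otherwise. Then $\sum_{k\in\F}S(u_{k})\preceq I$. Since $B_{k}\succeq0$, the Cauchy--Schwarz inequality and Lemma \ref{lem:2.4} give
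\[
\sum_{i}s_{i}=\sum_{k\in\F}\la B_{k}h_{k},u_{k}\ra\le\Big(\sum_{k\in\F}\la B_{k}h_{k},h_{k}\ra\Big)^{\frac12}\Big(\sum_{k\in\F}\la B_{k}u_{k},u_{k}\ra\Big)^{\frac12}\le\sqrt{2V_{N}W}.\qedhere
\]
\end{proof}

\begin{theorem}
\label{thm:3.1}
Let (\ref{eq:2.2}) hold in setting (I). For all $N\ge1$, Algorithm 2 guarantees
\begin{equation}
\tilde f(x_{N})-\tilde f(x^{*})\le\frac{3\mu R^{2}}{2N^{3}}+113\left(\frac{LR^{2}}{N^{2}}+\frac{6H_{\nu}R^{2+\nu}}{N^{1+\nu}}\right).
\label{eq:3.2}
\end{equation}
\end{theorem}

\begin{proof}
Fix $k\in\F$ and a coordinate. Denote the corresponding entries of $e_{k}$, $h_{k}$, $M_{k}$, $M_{k+1}$ by $e$, $h$, $m$, $m_{+}$. We have $|h|\le R$ and $e^{2}=R^{2}(m_{+}^{2}-m^{2})\le2R^{2}m_{+}(m_{+}-m)$. Hence
\begin{align*}
2eh-\frac{m}{2}h^{2}&\le2eh-\frac{m_{+}}{2}h^{2}+\frac{R^{2}}{2}(m_{+}-m)\\
&\le\frac{2e^{2}}{m_{+}}+\frac{R^{2}}{2}(m_{+}-m)\le\frac{9R^{2}}{2}(m_{+}-m).
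\end{align*}
Summing over the coordinates and over $k\in\F$, and subtracting $W$, we obtain
\[
\sum_{k\in\F}\left(\la e_{k},h_{k}\ra-\tfrac12\|h_{k}\|_{M_{k}}^{2}\right)\le\frac{9R^{2}}{2}\left(\tr(M_{N+1})-\mu\right)-W.
\]
By Theorem \ref{thm:2.1} and Lemma \ref{lem:3.1},
\[
A_{N}\big(\tilde f(x_{N})-\tilde f(x^{*})\big)\le\frac{\mu R^{2}}{2}+5R\sqrt{2V_{N}W}-W\le\frac{\mu R^{2}}{2}+\frac{25}{2}R^{2}V_{N},
\]
where the last step is a maximization over $W\ge0$. Dividing by $A_{N}$ and using (\ref{eq:2.7}) gives (\ref{eq:3.2}).
\end{proof}

The method does not depend on $\nu$, so (\ref{eq:3.2}) also holds with $\nu=0$ and $H_{0}=2L$. For any $\mu\le L$ the error is therefore at most an absolute constant times (\ref{eq:1.1}). The theorem also covers the smoothness assumption of \cite{GN}, now measured in the maximum norm.

\begin{corollary}
\label{cor:3.1}
Suppose that $\|\nabla^{2}f\|\le L$ on $\dom\psi$, that $D^{3}f$ is $L_{f}$-Lipschitz continuous on $\E$, and that $\mu\le L$. Then Algorithm 2 guarantees
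\[
\tilde f(x_{N})-\tilde f(x^{*})=\mathcal{O}\left(\frac{LR^{2}+\sqrt{LL_{f}}\,R^{3}}{N^{2}}\right).
\]
\end{corollary}

\begin{proof}
We bound the third derivative by convexity, as in \cite{NES21}. For $x\in\dom\psi$, $\tau>0$ and $\|h\|,\|u\|\le1$,
\[
0\le\la\nabla^{2}f(x\pm\tau h)u,u\ra\le L\pm\tau D^{3}f(x)[h,u,u]+\tfrac12L_{f}\tau^{2}.
\]
Optimizing over $\tau$ yields $|D^{3}f(x)[h,u,u]|\le\sqrt{2LL_{f}}$. By polarization in $u$, (\ref{eq:2.2}) holds with $\nu=1$ and $H_{1}=2\sqrt{2LL_{f}}$.
\end{proof}

\begin{remark}
\label{rem:3.1}
Theorem \ref{thm:3.1} does not follow from bounds that use one diagonal majorant of all Hessians. Let $n\ge2$ and $f(x)=\ln\sum_{i}\exp(x^{(i)}\ln n)$ on $[-1,1]^{n}$. Up to powers of $\ln n$, its second and third derivatives are central moments, so $L\le\ln^{2}n$ and $H_{1}\le2\ln^{3}n$. At the $i$th coordinate vector, the $i$th diagonal entry of the Hessian is $p(1-p)\ln^{2}n$ with $p=n/(2n-1)$. Thus every diagonal matrix that dominates all Hessians on the cube has trace at least $\frac29n\ln^{2}n$.
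\end{remark}

\section{Adaptive Method for the Spectral Norm}

In setting (II) the parameter has a left and a right block, and $e_{k}$ does not show how the increase should be divided between them. We use the other half of the certificate, the step $h_{k}$.

\begin{mdframed}
\noindent\textbf{Algorithm 3}\\[0.2cm]
\textbf{Steps 0 and 1.} As in Algorithm 2.\\[0.2cm]
\textbf{Step 2.} Set
\begin{equation}
M_{k+1}=M_{k}+R^{-2}M_{k}^{\frac12}S(h_{k})M_{k}^{\frac12}
\label{eq:4.1}
\end{equation}
and go to Step 1.
\end{mdframed}

This rule is multiplicative, so a polynomial bound on the parameter gives a logarithmic bound on the failed steps. We prove this in both settings, for later use. Define
\[
\Lambda_{N}(\kappa)=\log_{2}\kappa\quad\text{in (I)},\qquad\Lambda_{N}(\kappa)=4+\tfrac12\ln^{2}(\kappa N)\quad\text{in (II)}.
\]

\begin{lemma}
\label{lem:4.1}
Let $\F\subseteq\{1,\ldots,N\}$, $\|h_{k}\|\le R$ and $M_{1}=(\mu/n)I$. Let $M_{k+1}$ be given by (\ref{eq:4.1}) for $k\in\F$, and let $M_{k+1}=M_{k}$ otherwise. Then
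\begin{equation}
R^{2}\tr(M_{N+1})=\mu R^{2}+\sum_{k\in\F}\|h_{k}\|_{M_{k}}^{2}.
\label{eq:4.2}
\end{equation}
If, in addition, $\tr(M_{N+1})\le\kappa\mu/n$, then
\begin{equation}
\lmax\Big(\sum_{k\in\F}S(h_{k})\Big)\le R^{2}\Lambda_{N}(\kappa).
\label{eq:4.3}
\end{equation}
\end{lemma}

\begin{proof}
Taking traces in (\ref{eq:4.1}) gives (\ref{eq:4.2}). The update is homogeneous in $M_k$, so for (\ref{eq:4.3}) we may assume $\mu=n$. Then $I\preceq M_{k}\preceq\kappa I$ for all $k\le N+1$. Put $X_{k}=R^{-2}S(h_{k})$, so that $0\preceq X_{k}\preceq I$.

In setting (I), $M_{N+1}=\prod_{k\in\F}(I+X_{k})$ is diagonal, and (\ref{eq:4.3}) follows from $t\le\log_{2}(1+t)$ for $t\in[0,1]$.

In setting (II), fix $k\in\F$ and write $M$, $M_{+}$, $X$ for $M_{k}$, $M_{k+1}$, $X_{k}$. For $t>0$ let
\[
P_{t}=(M+tI)^{-\frac12},\qquad F_{t}=M^{\frac12}(M+tI)^{-1},\qquad U_{t}=P_{t}M^{\frac12}XM^{\frac12}P_{t}.
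\]
Then $0\preceq U_{t}\preceq I$, so $I-(I+U_{t})^{-1}\succeq\frac12U_{t}$. Consequently,
\[
(M+tI)^{-1}-(M_{+}+tI)^{-1}=P_{t}\left[I-(I+U_{t})^{-1}\right]P_{t}\succeq\tfrac12F_{t}XF_{t}.
\]
The integral of the left-hand side over $t\in(0,\infty)$ is $\ln M_{+}-\ln M$. Thus
\begin{equation}
\int_{0}^{\infty}F_{t}XF_{t}\,{\rm d}t\preceq2\left(\ln M_{+}-\ln M\right).
\label{eq:4.4}
\end{equation}
To recover $X$ from this integral, consider
\[
T=\frac1\pi\int_{1/N}^{\kappa N}F_{t}\,\frac{{\rm d}t}{\sqrt t}.
\]
If $\lambda\in[1,\kappa]$ is an eigenvalue of $M$, the corresponding eigenvalue of $I-T$ is
\[
\frac2\pi\left(\arctan\sqrt{\frac{\lambda}{\kappa N}}+\arctan\sqrt{\frac{1}{\lambda N}}\right)\in\left[0,\frac{4}{\pi\sqrt N}\right].
\]
Let $|\cdot|$ be the Euclidean norm of $\R^{n}$ and let $|z|=1$. By the Cauchy--Schwarz inequality and (\ref{eq:4.4}),
\begin{align*}
\la Xz,z\ra&\le2|X^{\frac12}Tz|^{2}+2|(I-T)z|^{2}\\
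&\le\frac{2}{\pi^{2}}\ln(\kappa N^{2})\int_{0}^{\infty}|X^{\frac12}F_{t}z|^{2}\,{\rm d}t+\frac{32}{\pi^{2}N}\\
&\le\frac{4}{\pi^{2}}\ln(\kappa N^{2})\la(\ln M_{+}-\ln M)z,z\ra+\frac{32}{\pi^{2}N}.
\end{align*}
When we sum over $k\in\F$, the matrix logarithms telescope to $\ln M_{N+1}\preceq(\ln\kappa)I$. Since $\ln(\kappa N^{2})\ln\kappa\le\ln^{2}(\kappa N)$, we obtain $\sum_{k\in\F}\la X_{k}z,z\ra\le\frac12\ln^{2}(\kappa N)+4$.
\end{proof}

The required bound on the parameter comes from the failed tests themselves.

\begin{theorem}
\label{thm:4.1}
Let (\ref{eq:2.2}) hold in setting (II). For all $N\ge1$, Algorithm 3 guarantees
\[
\tilde f(x_{N})-\tilde f(x^{*})\le\frac{3\mu R^{2}}{2N^{3}}+72\,\Lambda_{N}(\kappa)\left(\frac{LR^{2}}{N^{2}}+\frac{6H_{\nu}R^{2+\nu}}{N^{1+\nu}}\right),
\]
where $\kappa=n\left(1+6N^{2}L/\mu\right)$.
\end{theorem}

\begin{proof}
For $k\in\F$, the failure of (\ref{eq:2.4}) and the bound $\|B_{k}\|\le3NL$ give
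\[
\|h_{k}\|_{M_{k}}^{2}<2\la B_{k}h_{k},h_{k}\ra\le6NLR^{2}.
\]
By (\ref{eq:4.2}), $\tr(M_{N+1})\le\mu+6N^{2}L=\kappa\mu/n$, so (\ref{eq:4.3}) applies. Substitute (\ref{eq:4.2}) into (\ref{eq:2.6}); the terms $\|h_{k}\|_{M_{k}}^{2}$ cancel. Lemma \ref{lem:2.4} with $u_{k}=h_{k}$ then yields
\[
A_{N}\big(\tilde f(x_{N})-\tilde f(x^{*})\big)\le\frac{\mu R^{2}}{2}+\sum_{k\in\F}\la B_{k}h_{k},h_{k}\ra\le\frac{\mu R^{2}}{2}+8V_{N}R^{2}\Lambda_{N}(\kappa).
\]
The statement follows from (\ref{eq:2.7}).
\end{proof}

\begin{remark}
Theorem \ref{thm:4.1} is a bound on oracle calls. For a spectral ball, subproblem (\ref{eq:2.3}) is an explicit strongly convex quadratic problem with one linear matrix inequality. It requires no access to $f$, but we have no closed form for its solution.
\end{remark}

\section{Lower Complexity Bounds}

We now show that both terms of (\ref{eq:1.1}) are necessary. The constructions are variants of known ones: the quadratic chain of \cite{NES04} and the locally smoothed maximum of \cite{GUN,CGM}. We give the details because the two bounds in (\ref{eq:2.2}) must hold simultaneously.

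\begin{lemma}
\label{lem:5.1}
Let $T\ge2$ and $q=\max\{4,\lceil3\ln T\rceil\}$. For $u\in\R^{T}$, define $s(u)$ by
\begin{equation}
\sum_{j=1}^{T}\big(1+u^{(j)}-s(u)\big)_{+}^{q}=1.
\label{eq:5.1}
\end{equation}
Then $\max_{j}u^{(j)}\le s(u)\le\max_{j}u^{(j)}+1$. The function $s$ is convex and three times continuously differentiable. In the maximum norm, $\|\nabla^{2}s\|\le11q$ and $\|D^{3}s\|\le909q^{2}$.
\end{lemma}

\begin{proof}
As a function of $s$, the sum in (\ref{eq:5.1}) is continuous and has a negative derivative wherever it is positive. It is at least one at $\max_{j}u^{(j)}$, and it vanishes at $\max_{j}u^{(j)}+1$. This gives existence, uniqueness and the two-sided bound. Since $q\ge4$, smoothness follows from the implicit function theorem.

Put $b_{j}=(1+u^{(j)}-s(u))_{+}\in[0,1]$ and $\sigma_{i}=\sum_{j}b_{j}^{q-i}$. Then $\sigma_{1}\ge1$. By H\"older's inequality, $\sigma_{i}\le T^{i/q}\le{\rm e}$ for $i\le3$. Let primes denote derivatives along a direction $h$ with $\|h\|\le1$, and put $r_{j}=h^{(j)}-s'$. Differentiating (\ref{eq:5.1}) gives $\sum_{j}b_{j}^{q-1}r_{j}=0$. Hence $|s'|\le1$ and $|r_{j}|\le2$. Two further differentiations give
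\begin{align*}
\sigma_{1}s''&=(q-1)\sum_{j}b_{j}^{q-2}r_{j}^{2},\\
\sigma_{1}s'''&=(q-1)(q-2)\sum_{j}b_{j}^{q-3}r_{j}^{3}-3(q-1)s''\sum_{j}b_{j}^{q-2}r_{j}.
\end{align*}
Thus $0\le s''\le4{\rm e}q\le11q$ and $|s'''|\le(8+66){\rm e}q^{2}\le202q^{2}$. The norm of a positive semidefinite form is attained on the diagonal. For a symmetric trilinear form, polarization loses at most the factor $3^{3}/3!=9/2$.
\end{proof}

\begin{theorem}
\label{thm:5.1}
Let $N\ge1$, $T=N+1$ and $Q=124qT$, with $q$ as in Lemma \ref{lem:5.1}. Assume that $n\ge T(T+1)$ in setting (I), or $\min\{n_{1},n_{2}\}\ge T(T+1)$ in setting (II). Let $\psi$ be the indicator function of the ball of radius $r=R/2$ centered at the origin. Consider a deterministic method that evaluates $f$ and $\nabla f$ at points $z_{1},\ldots,z_{N}\in\E$ and returns $z_{T}$. Then there is a convex function $f$ satisfying (\ref{eq:2.2}) on all of $\E$ such that
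\[
\tilde f(z_{T})-\tilde f(x^{*})\ge\max\left\{\frac{Lr^{2}}{8T^{2}},\ \frac12\min\left\{\frac{Lr^{2}}{Q},\frac{H_{\nu}r^{2+\nu}}{Q^{1+\nu}}\right\}\right\}.
\]
\end{theorem}

\begin{proof}
After rescaling the variable we may assume $r=1$. Fix $T$ disjoint groups of $T+1$ coordinates, using diagonal entries in setting (II). When the method produces $z_{t}$, choose $c_{t}\in\E$ supported on the $t$th group and orthogonal to $z_{1},\ldots,z_{t}$. Normalize it so that the absolute values of its entries sum to one. Then
\begin{equation}
|\la c_{j},x\ra|\le\|x\|\quad\text{for all }x,\qquad\la c_{j},z_{t}\ra=0\quad\text{for }j\ge t.
\label{eq:5.2}
\end{equation}
Let $\hat x$ be the entrywise sign of $\sum_{j}c_{j}$. It satisfies $\|\hat x\|\le1$ and $\la c_{j},\hat x\ra=1$ for all $j$. For each of the two functions below, the value and the gradient at $z_{t}$ depend only on $c_{1},\ldots,c_{t}$. The answers of the oracle can therefore be given while the vectors are being chosen. We use the function that yields the larger bound.

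The first function is
\[
f(x)=\frac{L}{8T}\Big[(1-\la c_{1},x\ra)^{2}+\sum_{j=2}^{T}\la c_{j-1}-c_{j},x\ra^{2}\Big].
\]
Its Hessian is constant and has norm at most $L$, and $f(\hat x)=0$. By (\ref{eq:5.2}), the terms with $j>t$ vanish at $z_{t}$ together with their gradients. At $z_{T}$, the $T$ numbers being squared sum to one. Hence $f(z_{T})\ge L/(8T^{2})$.

The second function is
\[
f(x)=\frac{G}{4T}\,s(u(x)),\qquad u^{(j)}(x)=4T\la c_{j},x\ra-2j,\qquad G=\min\left\{\frac LQ,\frac{H_{\nu}}{Q^{1+\nu}}\right\}.
\]
By Lemma \ref{lem:5.1}, $\|\nabla^{2}f\|\le44qTG\le GQ/2$ and $\|D^{3}f\|\le909(4qT)^{2}G\le GQ^{2}$. Therefore
\[
\|\nabla^{2}f(x)-\nabla^{2}f(y)\|\le GQ\min\{1,Q\|x-y\|\}\le GQ^{1+\nu}\|x-y\|^{\nu},
\]
and (\ref{eq:2.2}) holds. For $j>t$ we have $1+u^{(j)}-s(u)\le1+u^{(j)}-u^{(t)}$, and the right-hand side is at most $-1$ at $z_{t}$. So in a neighborhood of $z_{t}$ these indices do not contribute to (\ref{eq:5.1}). Finally, $s(u(z_{T}))\ge-2T$ and $s(u(-\hat x))\le-4T$, which gives $f(z_{T})-f(-\hat x)\ge G/2$.
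\end{proof}

Since $Q=\mathcal{O}(N\ln(N+1))$, Theorems \ref{thm:3.1}, \ref{thm:4.1} and \ref{thm:5.1} establish (\ref{eq:1.1}). In setting (I) with $\nu=1$ and $H_{1}R\le L$, the minimax error is $\Theta(LR^{2}/N^{2})$ with absolute constants.

\section{Eigenvalue Minimization}

In this section the smooth part of the objective is replaced by a nonsmooth one. In either setting, consider
\begin{equation}
\min_{x\in\E}\ \varphi(x)\equiv\lmax(\A x+C)+\psi(x).
\label{eq:6.1}
\end{equation}
Here $\psi$ is as in Section 2, $C$ is a symmetric $d\times d$ matrix, and $\A$ is a linear map from $\E$ into such matrices. Let $\|\A\|$ be the largest spectral norm of $\A h$ over $\|h\|\le1$. For $Y\succeq0$ with unit trace, the computable quantity
\[
{\rm gap}(x,Y)=\varphi(x)-\min_{z\in\E}\left\{\la Y,\A z+C\ra+\psi(z)\right\}
\]
is an upper bound for $\varphi(x)-\min\varphi$. The next solver takes an estimate $G$ of $\|\A\|$. After a failed test, it enlarges $M$ and applies the quadratic correction of \cite{SL}.

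\begin{mdframed}
\noindent\textbf{Algorithm 4}\\[0.2cm]
\textbf{Step 0.} Take $x_{0}\in\dom\psi$, $G>0$ and $N\ge1$. Set $\eta=1/(2GR)$, $\mu=G/R$, $M_{1}=(\mu/n)I$, $Z_{0}=0$, $C_{0}=\A x_{0}+C$ and $k:=1$.\\[0.2cm]
\textbf{Step 1.} Compute $P_{k}=Z_{k-1}+\eta C_{k-1}$, $Y_{k}=\exp(P_{k})/\tr(\exp(P_{k}))$ and
\[
x_{k}=\arg\min_{x\in\E}\left\{\la\A^{*}Y_{k},x\ra+\psi(x)+\tfrac12\|x-x_{k-1}\|_{M_{k}}^{2}\right\}.
\]
Set $h_{k}=x_{k}-x_{k-1}$, $C_{k}=\A x_{k}+C$ and $E_{k}=\eta(C_{k}-C_{k-1})$.\\[0.2cm]
\textbf{Step 2.} If
\begin{equation}
\la Y_{k},E_{k}^{2}\ra\le\frac{\eta}{2}\|h_{k}\|_{M_{k}}^{2},
\label{eq:6.2}
\end{equation}
set $Z_{k}=P_{k}+E_{k}$ and $M_{k+1}=M_{k}$. Otherwise, set $Z_{k}=P_{k}+E_{k}-E_{k}^{2}$ and compute $M_{k+1}$ by (\ref{eq:4.1}).\\[0.2cm]
\textbf{Step 3.} If $k<N$, increase $k$ by one and go to Step 1. Otherwise, return $\bar x=\frac1N\sum_{j=1}^{N}x_{j}$ and $\bar Y=\frac1N\sum_{j=1}^{N}Y_{j}$.
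\end{mdframed}

\begin{theorem}
\label{thm:6.1}
If $G\ge\|\A\|$, the output of Algorithm 4 satisfies
\begin{equation}
{\rm gap}(\bar x,\bar Y)\le\frac{GR}{N}\left[2\ln d+\frac12+\frac K2\,\Lambda_{N}\big(n(N+1)\big)\right].
\label{eq:6.3}
\end{equation}
\end{theorem}

\begin{proof}
Let $\F$ be the set of iterations at which (\ref{eq:6.2}) fails, and write $\Lambda=\Lambda_{N}(n(N+1))$. The eigenvalues of $E_{k}=\eta\A h_{k}$ lie in $[-\frac12,\frac12]$. So for $k\in\F$ we have $\|h_{k}\|_{M_{k}}^{2}<1/(2\eta)=\mu R^{2}$. By (\ref{eq:4.2}), $\tr(M_{N+1})\le(N+1)\mu$, and (\ref{eq:4.3}) holds with $\kappa=n(N+1)$.

For a Euclidean unit vector $z\in\R^{d}$, the symmetric bilinear form $(u,w)\mapsto\la(\A u)z,(\A w)z\ra$ has norm at most $G^{2}$. Applying Lemma \ref{lem:2.1} to it and maximizing over $z$, we get
\begin{equation}
\lmax\Big(\sum_{k\in\F}E_{k}^{2}\Big)\le\eta^{2}KG^{2}R^{2}\Lambda=\frac{K\Lambda}{4}.
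\label{eq:6.4}
\end{equation}

The function $\Phi(Z)=\ln\tr(\exp Z)$ is convex and $\nabla\Phi(P_{k})=Y_{k}$. Hence
\[
\Phi(P_{k})\le\Phi(Z_{k-1})+\eta\la Y_{k},C_{k-1}\ra.
\]
The Golden--Thompson inequality states that $\tr(\exp(P+U))\le\tr(\exp P\exp U)$ for symmetric $P$ and $U$. Together with $\ln t\le t-1$, it gives
\[
\Phi(Z_{k})\le\Phi(P_{k})+\la Y_{k},\exp(Z_{k}-P_{k})-I\ra.
\]
For $|t|\le\frac12$ we have $\exp(t-t^{2})\le1+t$ and $\exp t\le1+t+t^{2}$. Thus the last inner product is at most $\la Y_{k},E_{k}\ra$ if $k\in\F$. If $k\notin\F$, it is at most $\la Y_{k},E_{k}\ra+\frac\eta2\|h_{k}\|_{M_{k}}^{2}$, by (\ref{eq:6.2}). Summation yields
\[
\Phi(Z_{N})\le\ln d+\eta\sum_{k=1}^{N}\la Y_{k},C_{k}\ra+\frac\eta2\sum_{k\notin\F}\|h_{k}\|_{M_{k}}^{2}.
\]
On the other hand, $Z_{N}=\eta\sum_{k=1}^{N}C_{k}-\sum_{k\in\F}E_{k}^{2}$ and $\Phi(Z_{N})\ge\lmax(Z_{N})$. In view of (\ref{eq:6.4}),
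\begin{equation}
\lmax\Big(\sum_{k=1}^{N}C_{k}\Big)-\sum_{k=1}^{N}\la Y_{k},C_{k}\ra\le GR\Big(2\ln d+\frac{K\Lambda}{2}\Big)+\frac12\sum_{k\notin\F}\|h_{k}\|_{M_{k}}^{2}.
\label{eq:6.5}
\end{equation}
Finally, Lemma \ref{lem:2.3} with $a_{k}=1$ and $g_{k}=\A^{*}Y_{k}$, combined with (\ref{eq:4.2}), shows that for every $x\in\dom\psi$,
\begin{equation}
\sum_{k=1}^{N}\left[\la Y_{k},C_{k}\ra+\psi(x_{k})\right]-N\left[\la\bar Y,\A x+C\ra+\psi(x)\right]\le\frac{GR}{2}-\frac12\sum_{k\notin\F}\|h_{k}\|_{M_{k}}^{2}.
\label{eq:6.6}
\end{equation}
Add (\ref{eq:6.5}) and (\ref{eq:6.6}), use the convexity of $\psi$, and maximize over $x$.
\end{proof}

The norm $\|\A\|$ need not be known. As in \cite{GN}, a violation of the predicted rate (\ref{eq:6.3}) certifies that the estimate $G$ is too small.

\begin{corollary}
\label{cor:6.1}
Let $0<\epsilon\le\|\A\|R$ and $\rho=\|\A\|R/\epsilon$. For $i=0,1,\ldots$, run Algorithm 4 with $G=2^{i}\epsilon/R$ and with the least $N$ for which the right-hand side of (\ref{eq:6.3}) is at most $\epsilon$. Stop as soon as ${\rm gap}(\bar x,\bar Y)\le\epsilon$. The total number of iterations is
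\[
\mathcal{O}\big(\rho\ln(2nd\rho)\big)\ \text{in setting (I)},\qquad\mathcal{O}\big(\rho\,[\ln d+\ln^{2}(2n\rho)]\big)\ \text{in setting (II)}.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:6.1}, the process stops no later than the first run with $2^{i}\ge\rho$. So $2^{i}\le2\rho$ in every run. Run $i$ has $\mathcal{O}(2^{i}\ln(2nd\rho))$ iterations in setting (I), and $\mathcal{O}(2^{i}[\ln d+\ln^{2}(2n\rho)])$ iterations in setting (II). It remains to sum a geometric series.
\end{proof}

\begin{remark}
In setting (I), write $\A x=\sum_{i}x^{(i)}D_{i}$. The iteration bound of \cite{JT} is proportional to $\lmax(\sum_{i}|D_{i}|)$, where $|D|=(D^{2})^{1/2}$. This number is never smaller than $\|\A\|$. If $b_{0},\ldots,b_{n}$ are orthonormal and $D_{i}=b_{0}b_{i}^{T}+b_{i}b_{0}^{T}$, it equals $n$, while $\|\A\|=\sqrt n$. For diagonal matrices $D_{i}$ the two constants coincide. In that case Corollary \ref{cor:6.1} recovers Sherman's rate \cite{SHE} up to logarithms, using only products with $\A$ and $\A^{*}$. These comparisons concern iteration counts, since we compute matrix exponentials exactly.
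\end{remark}

\section{Conclusion}

We determined, up to logarithmic factors, the deterministic first-order complexity of convex minimization with a H\"older continuous Hessian in the maximum and spectral norms. With a Lipschitz continuous Hessian, gradients alone give the accelerated rate $N^{-2}$, which is unattainable in these norms when only the gradient is Lipschitz continuous. The methods enlarge a matrix regularization parameter when the inner solver fails its test. Grothendieck's inequality, applied to the increments of the Hessian along the trajectory, bounds the total cost of the failures. The same mechanism solves eigenvalue minimization problems in $\tilde{\mathcal{O}}(\|\A\|R/\epsilon)$ iterations. We do not know whether the dependence on $L_{f}$ in Corollary \ref{cor:3.1} is optimal, or whether the logarithms in Theorem \ref{thm:4.1} can be removed.

\end{document}
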